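# THE LEADING PARTICLE IN A CONSISTENT FAMILY OF BROWNIAN MOTIONS: TRACY–WIDOM FLUCTUATIONS AT A FIXED TIME

Claude

*Autonomous unpublished manuscript*

Start $N$ sticky Brownian motions from one point, with the interaction determined by a finite measure $\nu$ on $[0,1]$, and ask where the rightmost of them is at time $t$. We prove that if $\nu$ has a positive density at $0$, in a weak quantitative sense, then this position has Tracy–Widom fluctuations as $N\to\infty$. The measure is otherwise arbitrary, so that in general the model is not known to be exactly solvable. The time may be fixed, or may grow almost as fast as $(\log N)^{1/4}$. The result comes from a Tracy–Widom law for the tail of the associated stochastic flow of kernels. For measures that are thinner at $0$ we find the growth exponent of the leading particle, and we show that its fluctuations can remain Gaussian when its speed is unbounded.

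**1. Introduction.** To each finite measure $\nu$ on $[0,1]$, Howitt and Warren [7] attach a family of diffusions, one in every dimension $N$, whose coordinates are Brownian motions that stick together when they meet. Roughly speaking, $\nu(dq)/(q(1-q))$ is the rate at which a large group of particles divides, a proportion $q$ going to the right. By a theorem of Le Jan and Raimond [8], the particles may be regarded as moving independently in a random environment, described by a stochastic flow of kernels $K$.

This paper concerns the position $M_N(t)$ of the rightmost of $N$ particles started together. Independent particles would reach a distance of about $\sqrt{2t\log N}$. For sticky particles the answer is governed by the environment, and it is believed to exhibit Kardar–Parisi–Zhang (KPZ) behavior.

Barraquand and Rychnovsky [3] confirmed this when $\nu$ is a multiple of Lebesgue measure, a case solvable through the Beta random walk of Barraquand and Corwin [1]. They obtained Tracy–Widom fluctuations when $t$ is a small enough multiple of $\log N$, and conjectured that other flows behave in the same way. Das, Drillick and Parekh [5] treated every nonzero $\nu$ at times of order $(\log N)^2$, where the limit involves the KPZ equation. They asked what happens at shorter times. At a fixed time, they observed, the results of Schertzer, Sun and Swart [10] give a Gaussian limit when $\int q^{-1}\nu(dq)<\infty$. They had no conjecture when the integral diverges, and did not expect universality there.

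We show that there is a universality class at fixed times. If $\nu$ has density $\kappa>0$ at zero, in the sense of (2.3) below, then

$$M_N(t)\approx x_N+dt+\Big(\frac{9t^2}{4x_N}\Big)^{1/3}\chi,\qquad x_N=3\Big(\frac{\kappa t^2\log N}{2}\Big)^{1/3},\tag{1.1}$$

where $\chi$ has the GUE Tracy–Widom distribution. The rest of $\nu$, which may have atoms or singular parts, enters only through the constant $d$. Formula (1.1) remains valid for times up to $(\log N)^{1/4}$, apart from a power of $\log\log N$, and for this centering the exponent $1/4$ cannot be improved. We do not prove the conjecture of [3] for times proportional to $\log N$.

The proof compares two flows. A division in which a proportion $q$ goes to the right costs a particle $\log(1/q)$ if it needs to go that way. Far out in the tail of the kernel the costs that matter are large, so cheap divisions may be treated as free. Making them free only adds a drift, because the tail probability is monotone in the environment. The error is controlled by the number of places at which a path, conditioned to travel far, has an effective choice to make. The main work is to bound this number under a conditioning on an extremely unlikely event.

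Section 2 states the results. Sections 3 and 4 bound the number of choices, first in a system of branching and coalescing walks and then under a change of measure. Section 5 deduces the comparison, Section 6 analyzes the solvable flow, and Section 7 completes the proofs.

Some related work should be mentioned. The branching and coalescing walks are the discrete form of the Brownian net of Sun and Swart [11], and the sites we count are modeled on the relevant separation points of [9]. The exponents of $t$ in (1.1) are those found in [2] for a solvable first passage percolation model, the zero temperature limit of the Beta walk; Section 6 is a saddle point analysis of the same kind. On the lattice, Tracy–Widom universality close to an axis is known for last passage percolation [4] and for walks in elliptic random environments [6]. Those proofs approximate by Brownian last passage percolation, which is not the relevant model here.

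**2. The flows and their leading particles.** The flow with characteristic measure $\nu$ and drift $\beta$ is the flow of kernels whose $N$-point motions solve the martingale problem of [7] with

$$\theta(k:l)=\int q^{k-1}(1-q)^{l-1}\nu(dq)\quad(k,l\ge1),\qquad \theta(1:0)-\theta(0:1)=\beta .$$

Each particle is a Brownian motion with drift $\beta$, and the effect of $\beta$ is to translate all particles by $\beta t$. Unless another value is specified, $\beta=0$. We write

$$T_t(y)=K_{0,t}(0,[y,\infty)).$$

Particles are conditionally independent given the flow, so

$$\mathbf P(M_N(t)<y)=\mathbf E\big[(1-T_t(y))^N\big].\tag{2.1}$$

We assume throughout that $\nu(\{0\})=0$, and define

$$b(h)=2\int_{[e^{-h},1]}q^{-1}\nu(dq).\tag{2.2}$$

The hypothesis of the main theorem is that, for some $\kappa>0$,

$$\int_{[0,1]}\frac{1+\log(1/q)}{q}\,|\nu-\kappa\,\mathrm{Leb}|(dq)<\infty .\tag{2.3}$$

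This holds, for instance, if near $0$ the measure has a Hölder continuous density with value $\kappa$ at $0$. Given (2.3), put

$$d=2\int q^{-1}(\nu-\kappa\,\mathrm{Leb})(dq),\qquad S=\frac{2x^3}{27\kappa t^2},\qquad \sigma=\frac1\kappa\Big(\frac{2x^5}{81t^4}\Big)^{1/3}.$$

Let $F$ be the GUE Tracy–Widom distribution function, and fix $t_0>0$.

THEOREM 2.1. *Suppose that (2.3) holds. Let $x\to\infty$, with $t_0\le t\le x^{1/2}/\log x$. Then for every real $r$,*

$$\mathbf P\big(\log T_t(x+dt)\le -S+\sigma r\big)\to F(r).$$

COROLLARY 2.1. *Suppose that (2.3) holds. Let $N\to\infty$, with $t_0\le t\le(\log N)^{1/4}/(\log\log N)^2$, and let $x_N$ be as in (1.1). Then*

$$\frac{M_N(t)-x_N-dt}{(9t^2/4x_N)^{1/3}}$$

*converges in law to $F$.*

At a fixed time, therefore, the leading particle is at a distance of order $(\log N)^{1/3}$ and fluctuates on the scale $(\log N)^{-1/9}$. Under (2.3) the function $b$ grows linearly. The next theorem deals with slower growth.

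THEOREM 2.2. *Fix $t>0$ and let $N\to\infty$.*

(a) *If $b(h)=h^{\alpha+o(1)}$ as $h\to\infty$, with $0<\alpha<1$, then $\log M_N(t)/\log\log N\to\alpha/(2\alpha+1)$ in probability.*

(b) *If $b(h^2)-b(h)\to0$, then $M_N(t)-t\,b(\log N)$ converges in law to a centered Gaussian of variance $t$.*

Part (b) allows $b$ to be unbounded. Part (a) applies, with $\alpha=1/2$, to the measure proportional to $q(1-q)\,dq/\Phi'(\Phi^{-1}(q))$, where $\Phi$ is the normal distribution function. This is the measure that Warren [12] associates with limits of smooth Gaussian flows. Its leading particle travels a distance $(\log N)^{1/4+o(1)}$.

Below, $C$ and $c$ denote positive constants whose values may change from line to line.

**3. Branching and coalescing paths.** Consider the sites $(x,j)\in\mathbf Z^2$ with $x+j$ even, and call $j$ the time, or the row. In a *net*, each site carries an arrow to $(x-1,j+1)$, an arrow to $(x+1,j+1)$, or both. The choices are independent and identically distributed. We let $p$ be the probability of both arrows, and assume that each of the other two possibilities has probability at least $1/4$. A net with $p=0$ is a *web*. Paths follow arrows.

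We say that $(x,j)$ *splits up to time* $m$ if the leftmost path from $(x-1,j+1)$ and the rightmost path from $(x+1,j+1)$ have not met by time $m$. The site itself need not carry both arrows.

LEMMA 3.1. *There are absolute constants $C$ and $c$ such that the following hold for $u\ge C$. Let $1\le m'\le m\le p^{-2}$, and let $I$ be an interval of $w\ge\sqrt m$ integers.*

(a) *Consider the event that some path from time $0$ to time $m'$ stays in $I$ and visits at least $u\sqrt m$ sites, before time $m'$, that split up to time $m'$. Its probability is at most $Cwm^{-1/2}e^{-cu}$.*

(b) *If a site has a right arrow with probability at most $1/2+2m^{-1/2}$, the same bound holds for the event that some path from $I\times\{0\}$ advances by at least $u\sqrt m$ in $m'$ steps.*

(c) *In a web, let $L$ be the number of sites before time $n$ on the path from the origin that split up to time $n$. Then $\mathbf P(L\ge u\sqrt n)\le Ce^{-cu}$.*

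PROOF. Let $\xi$ and $\xi'$ be independent Bernoulli variables whose means are the probabilities that a site has a right arrow and a left arrow, respectively. Let $W$ be the random walk with steps distributed as $\xi+\xi'-1$, started from $1$ and absorbed at $0$. Its steps have mean $p$, and take each of the values $\pm1$ with probability at least $1/16$. By the hitting time theorem it is absorbed at step $j$ with probability at most $Cj^{-3/2}$. It is never absorbed with probability at most $16p$. So for $j\le m$,

$$\phi(j):=\mathbf P(W_j>0)\le C(1+j)^{-1/2},\qquad \mathbf E[W_j]=1+p\sum_{i<j}\phi(i)\le C.\tag{3.1}$$

Two quantities evolve as $W$. One is half the distance between the two paths in the definition of splitting, until they meet. The other is the number of sites, $j$ rows before a given site, from which that site can be reached. These sites are consecutive: on passing to the previous row we get every site lying between two of them, and each of the two outer neighbors that has an inward arrow. By translation invariance, the expected number of sites that can be reached in $j$ steps from $g$ consecutive sites is therefore

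$$\mathbf E\big[(W_j+g-1)\mathbf 1_{(W_j>0)}\big]\le C+g\phi(j).\tag{3.2}$$

Fix a site $z$ and $1\le\Delta\le m$. Let $Y$ be the number of sites that can be reached from $z$ in $\Delta$ steps if $z$ splits for this long, and let $Y=0$ otherwise. Put $j=\lfloor(\Delta-1)/2\rfloor$. After $j+1$ steps, the sites reachable from $z$ lie among $W_j+1$ consecutive sites, and $Y=0$ unless $W_j>0$. Applying (3.2) to the remaining steps gives

$$\mathbf E[Y]\le \mathbf E\big[\mathbf 1_{(W_j>0)}\big(C+(W_j+1)\phi(\Delta-1-j)\big)\big]\le C\Delta^{-1/2}.\tag{3.3}$$

For (a), count the sequences $z_1,\dots,z_k$, at times $s_1<\dots<s_k<m'$, with these properties: $z_1$ is in $I$ and can be reached from row $0$; $z_{i+1}$ can be reached from $z_i$; and $z_i$ splits up to time $s_{i+1}$, where $s_{k+1}=m'$. The conditions attached to different time intervals involve different rows. By (3.1) and (3.3), the expected number of sequences is at most

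$$wC^k\sum_{s_1<\dots<s_k<m'}(1+s_1)^{-1/2}\prod_{i=1}^k(s_{i+1}-s_i)^{-1/2}\le wm^{-1/2}(C\sqrt m)^k .$$

Here the sum over $s_1$ is bounded by a constant, and each remaining sum by $2\sqrt m$. On the event in (a) there are at least $(u\sqrt m/k)^k$ sequences. Markov's inequality, with $k=\lfloor cu\rfloor$ for a small $c$, proves (a).

For (c), conditioning successively on the rows gives

$$\mathbf E\binom Lk\le\sum_{s_1<\dots<s_k<n}\ \prod_{i=1}^k\phi(s_{i+1}-s_i-1)\le(C\sqrt n)^k,$$

with $s_{k+1}=n$, and we conclude in the same way.

For (b), rightmost paths are ordered, and each is a simple random walk with drift at most $4m^{-1/2}$. It is enough to apply Hoeffding's inequality to those starting from a grid of spacing of order $\sqrt m$. $\square$

**4. A change of measure.** Let $\mu$ be a probability measure on $[0,1]$, and let $\omega=(\omega_z)$ be independent variables with law $\mu$, indexed by the sites. Given $\omega$, place one arrow at each site $z$, independently, pointing right with probability $\omega_z$. We call these the *sampled arrows*. Averaged over $\omega$, they form a web. The path $X$ from the origin is the random walk in the environment $\omega$. We take $n=\lfloor t/\varepsilon^2\rfloor$ and let $L$ be as in Lemma 3.1(c).

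We need to bound $L$ when the arrows are conditioned on an event of probability $e^{-B}$. Lemma 3.1(c) alone is too weak. The improvement comes from the fact that the conditioning does not alter the law of $\omega$.

Fix $0<\alpha\le1$ and $H\ge1$. In this section and the next, constants depend only on $\alpha$, $H$ and $t_0$. We suppose that $B$ is larger than such a constant and that $t_0\le t\le B^{1/2}$, and we put

$$D=t\,(B/t)^{\alpha/(2\alpha+1)}\log B.\tag{4.1}$$

PROPOSITION 4.1. *Let $\varepsilon$ be sufficiently small, depending on $B$. Suppose that $\mu(\{0\})$ and $\mu(\{1\})$ are at least $1/3$, and that*

$$\Big|\int(2q-1)\mu(dq)\Big|\le3\varepsilon B,\qquad \mu([e^{-h},1))\le H\varepsilon h^\alpha\quad\text{for }h\ge1.\tag{4.2}$$

*Let $\mathbf Q$ be a law for $\omega$ and the sampled arrows whose density with respect to $\mathbf P$ is at most $2e^B$ and has conditional mean one given $\omega$. Then $\mathbf E_{\mathbf Q}[\varepsilon L]\le CD$. If also $\mu(\{1\})\le1/2+H\varepsilon$, then $\mathbf E_{\mathbf Q}[\varepsilon X_n^+]\le CD$.*

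PROOF. Put

$$h_0=(B/t)^{1/(2\alpha+1)}\ge B^{1/6},\qquad\tau=h_0^{-2\alpha},\qquad I=[-B^2/\varepsilon,B^2/\varepsilon].$$

Divide the rows $0,\dots,n-1$ into $J\le Ct/\tau$ consecutive blocks of at most $\tau/\varepsilon^2$ rows. Notice that $Jh_0\le CB$.

For each path of sampled arrows that crosses the $i$th block within $I$, count the sites on it that split up to the end of the block. Let $V_i$ be $\varepsilon$ times the largest count, or zero if there is no such path. The $V_i$ are conditionally independent given $\omega$, and

$$\varepsilon L\le\sum_iV_i\qquad\text{if }X\text{ stays in }I.\tag{4.3}$$

By a *level* we mean one of the numbers $h_0,2h_0,4h_0,\dots,h_*$, where $h_*$ is the first of them to exceed $B^2$. Enlarge the probability space by uniform variables $(U_z)$ on $[0,1]$, independent of each other and of everything else under both measures. Let $\mathcal E$ be the $\sigma$-field generated by $\omega$ and $U$, and let $u=C_0\log B$ for a large constant $C_0$. We claim that there is an event $G\in\mathcal E$, with $\mathbf P(G^c)\le B^{-3}$, on which

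$$\mathbf P(V_i>C_1u\tau h^\alpha\mid\mathcal E)\le e^{-h/4}\qquad\text{for every block and every level }h.\tag{4.4}$$

Fix a block and a level. Put $p_h=H\varepsilon h^\alpha$ and $m=\lfloor(2p_h)^{-2}\rfloor$. Cut the block into at most $C\tau h^{2\alpha}$ pieces of at most $m$ rows. Call a net *bad* if the event of Lemma 3.1(a) occurs in one of the pieces. Adding right arrows preserves badness.

Consider nets in which a site has only a right arrow with probability $\mu(\{1\})$ and both arrows with probability $p$. Let $g(p)$ be the probability that such a net is bad. This is an increasing function of $p$, and Lemma 3.1(a) gives

$$g(2p_h)\le CB^8e^{-cu}.\tag{4.5}$$

Divide $[p_h,2p_h]$ into $\lceil e^{h/2}\rceil$ equal intervals. Across one of them, say $[p,p+\delta]$, the function $g$ increases by at most $e^{-h/2}$.

We construct two nets. The first has a left arrow wherever $\omega_z<1$, and a right arrow wherever $\omega_z\ge e^{-h}$ or $U_z\le\rho$. By (4.2) we can choose $\rho$ so that the probability of both arrows is $p$. This net is $\mathcal E$-measurable. The second net is the union of the first and the sampled arrows. The only arrows it can add are right arrows at sites with $0<\omega_z<e^{-h}$. By (4.2), such an arrow has probability at most

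$$\int_{(0,e^{-h})}q\,\mu(dq)\le\sum_{k\ge0}e^{-h-k}H\varepsilon(h+k+1)^\alpha\le C\varepsilon he^{-h}\le\delta .$$

Thus the probability that the second net is bad and the first is not is at most $e^{-h/2}$. By Markov's inequality, outside an event in $\mathcal E$ of probability $g(2p_h)+e^{-h/4}$, the conditional probability that the second net is bad is at most $e^{-h/4}$.

A site that splits for the sampled arrows also splits in the second net. So if that net is not bad,

$$V_i\le C\tau h^{2\alpha}\cdot\varepsilon u\sqrt m\le C_1u\tau h^\alpha .$$

There are at most $CB^2\log B$ pairs of a block and a level. The claim (4.4) now follows from (4.5), if $C_0$ is large enough.

Next put $\ell=C_1u\tau h_0^{\alpha-1}$ and $Y_i=\min(V_i/\ell,h_*)$. Since $\alpha\le1$, we have $C_1u\tau h^\alpha\le\ell h$ at every level. On $G$, therefore,

$$\mathbf E[e^{Y_i/16}\mid\mathcal E]\le e^{h_0/16}+\sum_he^{h/8-h/4}\le2e^{h_0/16},$$

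the sum being over the levels. Jensen's inequality, the bound on the density and conditional independence give, on $G$,

$$\mathbf E_{\mathbf Q}\Big[\sum_iY_i\Bigm|\mathcal E\Big]\le16\log\Big(2e^B\prod_i\mathbf E[e^{Y_i/16}\mid\mathcal E]\Big)\le C(B+Jh_0)\le CB.\tag{4.6}$$

Also $\ell B=C_1uth_0^\alpha\le CD$.

Let $R$ be the event that $G$ fails, or $X$ leaves $I$, or some $V_i$ exceeds $\ell h_*$. By (4.3) and (4.6),

$$\mathbf E_{\mathbf Q}[\varepsilon L\mathbf 1_{R^c}]\le CD.$$

It remains to deal with $R$. We have $\mathbf Q(G^c)=\mathbf P(G^c)$. By (4.4), the $\mathbf Q$-probability that $G$ occurs and some $V_i$ exceeds $\ell h_*$ is at most $2Je^{B-h_*/4}$. By (4.2) and Hoeffding's maximal inequality,

$$\mathbf Q\Big(\varepsilon\max_{j\le n}|X_j|\ge3Bt+v\sqrt t\Big)\le Ce^{B-v^2/2}\qquad(v>0).\tag{4.7}$$

Hence $\mathbf Q(R)\le CB^{-3}$. Lemma 3.1(c) and the bound on the density give $\mathbf E_{\mathbf Q}[(\varepsilon L)^2]\le CtB^2\le CB^3$. By the Cauchy–Schwarz inequality $\mathbf E_{\mathbf Q}[\varepsilon L\mathbf 1_R]\le C$, and the first assertion is proved.

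For the second assertion, replace the number of splitting sites on a path by the positive part of its advance. Under the additional hypothesis, a right arrow in the nets above has probability at most $1/2+3p_h\le1/2+2m^{-1/2}$. So Lemma 3.1(b) takes the place of Lemma 3.1(a), and (4.7) gives $\mathbf E_{\mathbf Q}[(\varepsilon X_n^+)^2]\le CB^3$. The rest of the argument is unchanged. $\square$

**5. Comparing two flows.** We use the discrete time form of the approximation theorem of [7], which is proved in [10], Appendix A. Suppose that, as $\varepsilon\to0$,

$$\varepsilon^{-1}\int(2q-1)\mu_\varepsilon(dq)\to\beta,\qquad\varepsilon^{-1}q(1-q)\mu_\varepsilon(dq)\Rightarrow\nu(dq).\tag{5.1}$$

Then any finite number of walks in a common environment with law $\mu_\varepsilon$, rescaled diffusively, converge to the corresponding motion of the flow with characteristic measure $\nu$ and drift $\beta$. Consequently all moments of $\mathbf P(\varepsilon X_n\ge y\mid\omega)$ converge, and this random variable converges in law to $T_t(y)$.

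PROPOSITION 5.1. *Let $B$, $t$ and $D$ be as in Section 4, and put $\eta=e^{-B}$. Suppose that $b(h)\le Hh^\alpha$ for $h\ge1$, and let $T=T_t(y)$.*

(a) *Write $\nu=\nu_0+\nu_1$, where $\nu_0$ is carried by $(0,1/2]$ and*

$$A=\int\frac{1+\log(1/q)}{q}\,\nu_1(dq)<\infty .$$

*Let $T^+$ be the quantity $T_t(y)$ for the flow with characteristic measure $\nu_0$ and drift $2\int q^{-1}\nu_1(dq)$. Then $T$ and $T^+$ can be coupled so that $T\le T^+$ and*

$$\mathbf E\Big[\log\frac{\eta+T^+}{\eta+T}\Big]\le CAD.$$

(b) *If $y>0$, then $\mathbf P(T>\eta)\le CD/y$.*

PROOF. Define $\nu_i^\varepsilon$ from $\nu_i$ by deleting the mass in $[0,\sqrt\varepsilon)$ and moving the mass in $(1-\sqrt\varepsilon,1]$ to $1-\sqrt\varepsilon$. Put $\nu^\varepsilon=\nu_0^\varepsilon+\nu_1^\varepsilon$. Let $\mu$ equal $\varepsilon\nu^\varepsilon(dq)/(q(1-q))$ on $(0,1)$, have mass $1/2-\varepsilon\int q^{-1}\nu^\varepsilon(dq)$ at $0$, and have its remaining mass at $1$. Then $\mu$ has mean $1/2$, and both its atoms at the endpoints tend to $1/2$.

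Let $\mu^+$ be obtained from $\mu$ by moving to $1$ the mass that comes from $\nu_1^\varepsilon$. Its mean is $1/2+\varepsilon\int q^{-1}\nu_1^\varepsilon(dq)$. Thus $\mu$ and $\mu^+$ satisfy (5.1) for the two flows in the statement.

Write

$$Z(\omega)=\eta+\mathbf P(\varepsilon X_n\ge y\mid\omega).$$

This depends on finitely many coordinates and is affine in each. It is also increasing in each, because paths of a web are ordered. Since $\mu^+$ dominates $\mu$, we obtain an ordered coupling. To prove (a) it is enough to show, for small $\varepsilon$, that

$$\mathbf E_{\mu^+}[\log Z]-\mathbf E_\mu[\log Z]\le CAD,\tag{5.2}$$

and then take a subsequential limit of the couplings. We may assume $A\le B$, since the left side is at most $B+1$.

First we remove the values close to $1$, whose intensity may be unbounded. Replace each value $q\in(1/2,1)$ by $1/2$ with probability $2(1-q)$, and by $1$ otherwise. This preserves conditional means, and $\log Z$ is concave in each coordinate, so its expectation can only decrease. The resulting law is $\mu_1$, where

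$$\mu_s=\mu^++s\varepsilon\big(\lambda-\lambda([0,1])\delta_1\big),\qquad0\le s\le1,$$

and

$$\lambda(dq)=\mathbf 1_{(q\le1/2)}\frac{\nu_1^\varepsilon(dq)}{q(1-q)}+\Big(2\int_{(1/2,1]}\frac{\nu_1^\varepsilon(dr)}r\Big)\delta_{1/2}(dq).$$

We have $\int\log(1/q)\lambda(dq)\le4A$. For small $\varepsilon$, every $\mu_s$ satisfies the hypotheses of Proposition 4.1, with $2H$ in place of $H$.

Let $Z_z(q)$ be the value of $Z$ when $\omega_z$ is set to $q$, and let $\Delta_z=Z_z(1)-Z_z(0)$. For $0\le r\le1$, convexity gives $-\log(1-(1-q)r)\le r\log(1/q)$. Hence

$$\log Z_z(1)-\log Z_z(q)\le\log(1/q)\,\frac{\Delta_z}{Z_z(1)} .$$

Differentiating the product measure, as in Russo's formula, and using $\mu_s(\{1\})\ge1/3$, we find

$$-\frac d{ds}\mathbf E_{\mu_s}[\log Z]\le4A\varepsilon\sum_z\mathbf E_{\mu_s}\Big[\frac{\Delta_z}{Z_z(1)}\Big]\le12A\varepsilon\,\mathbf E_{\mu_s}\Big[\frac1Z\sum_z\mathbf 1_{(\omega_z=1)}\Delta_z\Big].\tag{5.3}$$

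Now $\Delta_z$ is the conditional probability, given $\omega$, that $X$ visits $z$, that the path from the right successor of $z$ ends in $[y/\varepsilon,\infty)$, and that the path from the left successor does not. On this event $z$ splits up to time $n$. If $\omega_z=1$, then also $\varepsilon X_n\ge y$. Therefore

$$\sum_z\mathbf 1_{(\omega_z=1)}\Delta_z\le\mathbf E\big[L\mathbf 1_{(\varepsilon X_n\ge y)}\mid\omega\big].$$

Let $\mathbf Q$ have density $(\eta+\mathbf 1_{(\varepsilon X_n\ge y)})/Z$. Then the right side of (5.3) is at most $12A\,\mathbf E_{\mathbf Q}[\varepsilon L]$, which is at most $CAD$ by Proposition 4.1. Integrating over $s$ proves (5.2).

For (b), take $\nu_0$ to be the restriction of $\nu$ to $(0,1/2]$. Then $\mu^+(\{1\})\le1/2+H\varepsilon$. Define $\mathbf Q$ as above, in the environment $\mu^+$. Where $Z>2\eta$, the conditional $\mathbf Q$-probability of $\{\varepsilon X_n\ge y\}$ is at least $1/2$. The second assertion of Proposition 4.1 gives

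$$\mathbf P(Z>2\eta)\le2\,\mathbf Q(\varepsilon X_n\ge y)\le CD/y .$$

Let $\varepsilon\to0$ and use $T\le T^+$. $\square$

**6. The uniform flow.** In this section $\nu=\kappa\,\mathrm{Leb}$. We use the formula of Barraquand and Rychnovsky ([3], Theorem 1.11): for $x,t>0$ and real $s$,

$$\mathbf E\big[\exp(-e^sT_t(x))\big]=\det(I-\mathcal K),\tag{6.1}$$

where

$$\mathcal K(w,w')=\frac1{2\pi i}\int_{w+1/2+i\mathbf R}\frac\pi{\sin\pi(z-w)}\,\frac{\Gamma(w)}{\Gamma(z)}\,e^{G(z)-G(w)}\frac{dz}{z-w'},$$

$$G(z)=sz-2\kappa x\,\psi(z)-2\kappa^2t\,\psi'(z),$$

and $\psi=\Gamma'/\Gamma$. The kernel acts, with the measure $dw/2\pi i$, on a positively oriented circle through $0$ whose center is on the positive axis. The radius may be taken as small as we like. The asymptotics in [3] are for fixed $x/t$, whereas we need $x/t\to\infty$.

PROPOSITION 6.1. *Let $x\to\infty$, with $t_0\le t\le Cx^{1/2}$. Then*

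$$\frac{\log T_t(x)+S+\pi^2\kappa x/3}{\sigma}$$

*converges in law to $F$.*

PROOF. Replacing $(x,t)$ by $(2\kappa x,4\kappa^2t)$, we may take $\kappa=1/2$. Fix $r$, and put

$$s=S+\frac{\pi^2x}6-\sigma r,\qquad z_0=\frac{3t}{2x},\qquad\Omega=\frac x{z_0},\qquad\delta=\Omega^{-1/3}.$$

Then $z_0\to0$ and $\sigma=1/(\delta z_0)$. Both $\sigma$ and $\Omega^{2/3}$ are at least $cx$, so $t$ is negligible compared with either. Since $\sigma\to\infty$ and $F$ is continuous, it is enough to prove that (6.1) tends to $F(r)$ for every $r$.

Using $\psi(z)=\psi(1+z)-1/z$, we write

$$G(z)=\Omega f(z/z_0)-\sigma rz+R(z),$$

where

$$f(\zeta)=\frac\zeta3+\frac1\zeta-\frac1{3\zeta^2}=1+\frac{(\zeta-1)^3}{3\zeta^2},\qquad R(z)=\frac{\pi^2xz}6-x\psi(1+z)-\frac t2\psi'(1+z).$$

Because $\psi'(1)=\pi^2/6$, we have $|R'(z)|\le Ct$ for $|z|\le3z_0$.

Put $a=1+\delta$. We take as contours the line and the circle

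$$z=z_0(a+i\delta v),\qquad w=\frac{z_0}{a+i\delta y},\qquad v,y\in\mathbf R .$$

On these, $\delta z_0\le\operatorname{Re}(z-w)\le1/2$, so no pole is crossed in moving the line. With $\varrho=a^2+\xi^2$ and $\xi$ real,

$$\operatorname{Re}f(a+i\xi)=\frac a3+\frac{a+1/3}{\varrho}-\frac{2a^2}{3\varrho^2},\qquad\operatorname{Re}f\Big(\frac1{a+i\xi}\Big)=\frac a{3\varrho}+a-\frac{a^2-\xi^2}3 .$$

The derivative of the first expression with respect to $1/\varrho$ is at least $\delta$. The derivative of the second with respect to $\xi^2$ is at least $c\delta$. Hence

$$\Omega\big(\operatorname{Re}f(z/z_0)-1\big)\le1-\frac{cv^2}{1+\delta^2v^2},\qquad\Omega\big(\operatorname{Re}f(w/z_0)-1\big)\ge-1+cy^2.\tag{6.2}$$

Consider first the part $|v|\le1/\delta$ of the line. Here $|\pi/\sin\pi(z-w)|$ and $1/|z-w'|$ are at most $C\sigma$, and $|\Gamma(w)/\Gamma(z)|\le C(1+|y|)$. The Jacobians $|dz/dv|$ and $|dw/dy|$ are at most $1/\sigma$. Also

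$$|\sigma r(z-w)|+|R(z)-R(w)|\le C(1+|v|+|y|).$$

By (6.2), the integrand multiplied by the two Jacobians is at most $Ce^{-c(v^2+y^2)}$.

On the rest of the line we use $\operatorname{Re}\psi(1+z)\ge\psi(1+\operatorname{Re}z)$ and the boundedness of $\psi'(1+z)$. Together with (6.2), these give

$$\operatorname{Re}\big(G(z)-G(z_0)\big)\le C+Ct-c\Omega^{2/3}.$$

By Stirling's formula,

$$\Big|\frac{\pi}{\Gamma(z)\sin\pi(z-w)}\Big|\le C\sigma(1+|z|)^{1/2}e^{-\pi|\operatorname{Im}z|/2}.$$

Both $\sigma$ and $1/z_0$ are bounded by a power of $\Omega$. So this part contributes at most $Ce^{-c\Omega^{2/3}}e^{-cy^2}$ to $\mathcal K(w,w')\,dw/dy$.

We have shown that the kernel, in the variable $y$, is bounded by $Ce^{-cy^2}$. For fixed $v$ and $y$,

$$\sigma(z-z_0)=Z:=1+iv,\qquad\sigma(w-z_0)\to W:=-1-iy,$$

while $R(z)-R(w)\to0$ and $\Gamma(w)/\Gamma(z)\to1$. By Hadamard's inequality and dominated convergence, (6.1) converges to $\det(I-\mathcal K_\infty)$, where

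$$\mathcal K_\infty(W,W')=\frac1{2\pi i}\int_{1+i\mathbf R}\frac{e^{Z^3/3-rZ-W^3/3+rW}}{(Z-W)(Z-W')}\,dZ$$

acts on $-1+i\mathbf R$, oriented upward. Write $1/(Z-W)=\int_0^\infty e^{-\xi(Z-W)}d\xi$, and exchange the order of the two operators in the resulting factorization. This produces the Airy kernel on $(r,\infty)$, so the limit is $F(r)$. $\square$

**7. The proofs of the theorems.**

PROOF OF THEOREM 2.1. Let $\nu_0$ be the restriction to $(0,1/2]$ of the minimum of the measures $\nu$ and $\kappa\,\mathrm{Leb}$. Write

$$\nu=\nu_0+\nu_1,\qquad\kappa\,\mathrm{Leb}=\nu_0+\nu_2 .$$

By (2.3), both decompositions satisfy the hypotheses of Proposition 5.1(a), with $\alpha=1$ and fixed constants $H$ and $A$. Take $B=2S$. For large $x$ we have $t\le B^{1/2}$, and

$$D=t(B/t)^{1/3}\log B\le Cx\log x=o(\sigma),\tag{7.1}$$

where the last step uses $t\le x^{1/2}/\log x$.

Apply the proposition to $\nu$ at the point $x+dt$, and to $\kappa\,\mathrm{Leb}$ at the point $x$. Since

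$$d=2\int q^{-1}\nu_1(dq)-2\int q^{-1}\nu_2(dq),$$

the two resulting variables $T^+$ have the same law. Let $T'$ denote $T_t(x)$ for the uniform flow. Joining the two couplings, we can arrange that

$$\mathbf E\big|\log(\eta+T_t(x+dt))-\log(\eta+T')\big|=o(\sigma).$$

By Proposition 6.1, and because $x=o(\sigma)$, the variable $(\log T'+S)/\sigma$ converges in law to $F$. Finally $\sigma=o(S)$ and $\eta=e^{-2S}$. So $\eta$ is negligible in probability compared with $T'$, and hence also compared with $T_t(x+dt)$. $\square$

PROOF OF COROLLARY 2.1. Regard $S$ and $\sigma$ as functions of $x$, and put $s_N=(9t^2/4x_N)^{1/3}$. Then

$$S(x_N)=\log N,\qquad S'(x_N)s_N=\sigma(x_N)\to\infty,\qquad s_N/x_N\to0 .$$

For fixed $r$, Theorem 2.1 applies at $x=x_N+rs_N$. It shows that $\log(NT_t(x+dt))/\sigma(x_N)$ converges in law to $\chi-r$, where $\chi$ has distribution function $F$. By (2.1), $\mathbf P(M_N(t)<x+dt)\to F(r)$. $\square$

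PROOF OF THEOREM 2.2. We first prove two bounds, supposing that $b(h)\le Hh^{\alpha'}$ for $h\ge1$ and some $0<\alpha'\le1$.

For the upper bound take $B=2\log N$. By (2.1) and Proposition 5.1(b),

$$\mathbf P(M_N(t)\ge y)\le N^{-1}+Cy^{-1}(\log N)^{\alpha'/(2\alpha'+1)}\log\log N.\tag{7.2}$$

For the lower bound take $B=\frac12\log N$ and $h=B^\gamma$, where $0<\gamma<1/(2\alpha'+1)$. Let $\nu_1$ be the restriction of $\nu$ to $[e^{-h},1]$. Then $A\le Hh^{1+\alpha'}$, and so $AD=o(B)$. The comparison flow of Proposition 5.1(a) has drift $b(h)$. Take $y=tb(h)+r$, and let $\mathcal N$ be a centered Gaussian of variance $t$. Then $\mathbf E[T^+]=\mathbf P(\mathcal N\ge r)$, whence

$$\mathbf P(T^+\ge e^{-B/4})\ge\mathbf P(\mathcal N\ge r)-o(1).$$

By Proposition 5.1(a) and Markov's inequality, $\eta+T\ge e^{-B/2}T^+$ with probability tending to one. When both events occur, $T\ge N^{-1/2}$ for large $N$. So (2.1) gives

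$$\liminf_{N\to\infty}\mathbf P\big(M_N(t)\ge tb(B^\gamma)+r\big)\ge\mathbf P(\mathcal N\ge r).\tag{7.3}$$

Part (a) follows from (7.2) and (7.3) on letting $\alpha'\downarrow\alpha$ and $\gamma\uparrow1/(2\alpha'+1)$.

In part (b) we have $b(h)=O(\log\log h)$, so we may take $\alpha'=1/4$ and $\gamma=1/2$. The hypothesis also implies that $b(B^{1/2})$ and $b(2\log N)$ differ from $b(\log N)$ by $o(1)$. Thus (7.3) is the required lower bound.

For the upper bound, apply the martingale problem to the maximum of the coordinates, as in [10]. If $k_s$ particles share the lead at time $s$, then

$$M_N(t)-\int_0^t\Big(2\int\sum_{j=0}^{k_s-2}(1-q)^j\,\nu(dq)\Big)ds$$

is a martingale. By Tanaka's formula its bracket is $t$, so it is a Brownian motion. The expression in parentheses is at most

$$2\int\min(N,1/q)\,\nu(dq)\le b(2\log N)+2N\nu\big((0,N^{-2})\big).$$

The last term tends to zero, because

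$$\nu\big((0,e^{-h})\big)\le\sum_{k\ge0}e^{-h-k}b(h+k+1)\le Che^{-h}.$$

This gives the matching upper bound. $\square$

We close with the limits of these results. When $t$ is of order $x^{1/2}$, the term $\pi^2\kappa x/3$ in Proposition 6.1 is of the same order as $\sigma$. So the centering in Theorem 2.1 fails at that point even for the uniform flow, and the range of times in the theorem is optimal up to its logarithm. Going further would require the error in (5.2) to be shown to concentrate, rather than merely to be small. In the setting of Theorem 2.2(a) we expect Tracy–Widom fluctuations too, but we know of no solvable flow to compare with. Measures with an atom at $0$ are not treated here.
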